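\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,parskip}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Z{\mathcal{Z}}
\def\Cy{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\bC{\mathbf{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\newenvironment{state}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newenvironment{proof}[1]{\par\noindent{\bf #1}}{\ \nolinebreak$\Box$\par\medskip}

\title{Gaps in the Singular Sets of Euclidean Area Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the equation
$$
\mathcal M(u)=\frac{2(n-1)}{\sqrt{1+|Du|^2}}\;\frac{\kappa u-x\cdot D_xu}{|x|^2+\kappa u^2},
\qquad \kappa=\frac n{n-1},
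\leqno 1.1
$$
for functions $u(x,y)$ of $(x,y)\in\R^2\times\R^\ell$. Here $n\ge3$ and $\mathcal M(u)=\dv(Du/\sqrt{1+|Du|^2})$. Deleting the two terms on the right which contain $x$ gives the Symmetric Minimal Surface Equation (SME) of Fouladgar and Simon \cite{FS23}, with $m=2n-1$.

Like the SME, 1.1 describes minimal submanifolds of Euclidean space which have a large symmetry group. Identify $\R^{2n}$ with $\C^n$. Let $\E$ be the space of trace-free symmetric real $2n\times2n$ matrices, with inner product $\tr AB$, and let $Q^\circ\in\E$ denote the trace-free part of a symmetric matrix $Q$. For each complex line $\lambda\subset\C^n$ put
$$
F_\lambda=\{Q^\circ:\ Q\text{ is symmetric with range in }\lambda\},\qquad \Z=\textstyle\bigcup_\lambda F_\lambda .
\leqno 1.2
$$
Each $F_\lambda$ has Euclidean coordinates $(x,s)\in\R^2\times\R$, with $s$ proportional to $\tr Q$. If $u=u(|x|,y)$ solves 1.1, then the set $\{s=u\}\subset\Z\times\R^\ell$ is a $U(n)$-invariant minimal submanifold of $\E\times\R^\ell$ of dimension $2n+\ell$. The solutions $u=0$ and $u=\kappa^{-1/2}|x|$ give the cylinders over
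$$
\bC_0=\{\omega\otimes\omega-i\omega\otimes i\omega:\ \omega\in\R^{2n}\},\qquad
\bC_*=\{(\omega\otimes\omega)^\circ:\ \omega\in\R^{2n}\}.
\leqno 1.3
$$
These are the complex and the real Veronese cones. Each has dimension $2n$, an isolated singularity, and link $\R P^{2n-1}$.

The SME was developed as a tool for finding out what the singular set of a minimal submanifold can look like. Using it, Simon \cite{Sim23} showed that any closed subset of the axis of a suitable cylindrical cone is the singular set of a nearby stable minimal hypersurface, provided the Euclidean metric is replaced by a $C^\infty$ perturbation. So for smooth metrics the singular set can have gaps, and even parts of fractional dimension. He pointed out that for real analytic metrics, and for the Euclidean metric in particular, these questions were open in all dimensions, for stable and unstable minimal submanifolds alike.

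We show that gaps do occur in Euclidean space, for area minimizing submanifolds, and with essentially arbitrary shape. Write
$$
\Cy_R(y_0)=\{(X,y)\in\E\times\R^\ell:\ |X|<R,\ |y-y_0|<R\},\qquad \Cy_R=\Cy_R(0),
$$
and let $B_R$ be the open ball of radius $R$ about $0$ in $\R^\ell$.

\begin{state}{1.4 Theorem.}
There is $n_0$ such that the following holds for all $n\ge n_0$ and $\ell\ge1$. Let $K\subset B_1$ be a compact $\ell$-dimensional submanifold with smooth boundary, not necessarily connected, and let $\eta>0$. Then there are a $C^1$ diffeomorphism $\Phi$ of $\R^\ell$ with $|\Phi-\mathrm{id}|_{C^1}<\eta$, and a $(2n+\ell)$-dimensional integral current $M$ without boundary in $\Cy_1$, area minimizing for the Euclidean metric, such that:

\emph{(i)} $\sing M=\{0\}\times\Phi(K)$, and the regular set of $M$ is connected.

\emph{(ii)} At each singular point $M$ has a unique tangent cone, of multiplicity one. It is $\bC_0\times\R^\ell$ over the interior of $\Phi(K)$, and $\bC_*\times\R^\ell$ over the boundary of $\Phi(K)$.

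\emph{(iii)} $\spt M$ lies within distance $\eta$ of $\bC_*\times\R^\ell$.
\end{state}

Taking for $K$ an interval, or a thin neighborhood of a given compact set, we obtain:

\begin{state}{1.5 Corollary.}
\emph{(i)} There is an area minimizing current in a Euclidean ball whose tangent cone at the center is the multiplicity one cylinder $\bC_*\times\R$, and whose singular set is a half-line ending at the center.

\emph{(ii)} For every compact $A\subset B_1$ and every $\eta>0$ there is an area minimizing current in $\Cy_1$ whose singular set contains $\{0\}\times A$ and lies in the $\eta$-neighborhood of this set.
\end{state}

Earlier constructions of irregular singular sets alter the metric. Besides \cite{Sim23}, whose examples were shown to be minimizing by Liu \cite{Liu26}, there are the examples of Liu \cite{Liu21} in higher codimension and those of Halavati and Spolaor \cite{HS26}.

In flat space two kinds of behavior were known at a point with a multiplicity one tangent cone $\bC\times\R$, where $\bC$ has an isolated singularity. The singular set can be a full curve through the point (see for example Mazzeo and Parker \cite{MP26}), or it can be the point alone (Sz\'ekelyhidi \cite{Sze21}). Sz\'ekelyhidi proved that nothing else happens for $O(p+1)\times O(q+1)$-invariant hypersurfaces with $p+q>6$. He suggested, as the most optimistic conjecture for hypersurfaces, that the singular set is always either the point or a real analytic curve through it. Corollary 1.5(i) shows that there is no such dichotomy in higher codimension. A cone with a singular link can of course have a singular ray, but its tangent cone at the end of the ray is then not a cylinder of this kind.

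Theorem 1.4 answers only part of Simon's question. The codimension is large, the singular sets have integer dimension, and, in contrast to \cite{Sim23}, the tangent cone changes at the edge of a gap. We do not decide whether Euclidean minimal hypersurfaces can have such gaps, or whether fractional dimension can occur.

The mechanism is as follows. The cone $\bC_*$ is the leaf $T=0$ of a foliation $\{T=b\}$ of the region $s>0$ of $\Z$ by minimal hypersurfaces. The leaves with $b>0$ are smooth and miss the origin. Those with $b<0$ all pass through the origin and have tangent cone $\bC_0$ there. We construct minimizers whose slice at $y$ is close to the leaf $b=\eps P(y)$, where $P$ is any polynomial, so that the singular set is close to $\{P\le0\}$. The function $T$ is homogeneous of degree less than $\frac12$. As a result the minimizer becomes more nearly cylindrical on approach to a point where $b$ changes sign, and this lets us identify the singular set exactly.

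Several of the tools are adapted from earlier work. Cones over orbits in a sum of two representations go back to Lawson and Osserman \cite{LO77}. The associated ODE was studied in \cite{DY06} and \cite{XYZ19}, with a plane in the role of $\bC_0$. The retraction in \S2 is a version of Lawlor's \cite{Law91}, and the foliation in \S3 is modeled on those of \cite{BDG69} and \cite{HS85}. The barriers in \S4 combine the subcalibrations of \cite{DP09} with the idea, from \cite{Sze21}, of varying the leaf along the axis and correcting by a power of the distance to the axis. The compactness argument in \S6 is in the tradition of De Giorgi and of \cite{Sav07}.

\section{The Symmetric Reduction}

Throughout, $n\ge3$ and $N=2n$. ``Invariant'' refers to the action of $U(n)$ on $\E$ by conjugation.

If $Q,Q'$ have ranges in complex lines, then $Q'-Q$ has rank at most $4$. Hence
$$
|(Q'-Q)^\circ|^2\ge(1-\tfrac2n)|Q'-Q|^2\ge\tfrac13|Q'-Q|^2 .
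\leqno 2.1
$$
So a point $p=Q^\circ\in\Z\setminus\{0\}$ determines $Q$ and $\lambda$. Write $Q=a\,\omega\otimes\omega+a'\,i\omega\otimes i\omega$ with $\omega\in\lambda$, $|\omega|=1$ and $a\ge a'$, and put
$$
r=|x|=\frac{a-a'}{\sqrt2}=\rho\cos\theta,\qquad s=\sqrt{\frac{n-1}{2n}}\,(a+a')=\rho\sin\theta,\qquad |\theta|\le\frac\pi2 .
$$
Then $|p|=\rho$ and $|Q|^2=r^2+\kappa s^2$. Also $\bC_0=\{\theta=0\}$ and $\bC_*=\{\theta=\theta_*\}$, where $\theta_*>0$ and $\sin^2\theta_*=\frac{n-1}{2n-1}$.

Moving $\omega$ with velocity $\zeta\in\lambda^\perp$ moves $p$ with velocity
$$
a(\zeta\otimes\omega+\omega\otimes\zeta)+a'(i\zeta\otimes i\omega+i\omega\otimes i\zeta).
$$
This vector is orthogonal to $F_\lambda$ and has length $\sqrt2\,|Q||\zeta|$. Let $H_p$ be the $(N-2)$-dimensional space of these vectors. It follows that $\Z$ is the cone over a compact embedded submanifold, with $T_p\Z=F_\lambda\oplus H_p$. It is orientable, since the stabilizer of $\lambda$ acts on $F_\lambda$ by rotations about the $s$-axis.

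The orbits are orthogonal to the $(r,s)$ directions, and their volume is a constant multiple of
$$
V=r\,|Q|^{2n-2}=\rho^{N-1}v(\theta),\qquad v(\theta)=\cos\theta\,\Bigl(1+\frac{\sin^2\theta}{n-1}\Bigr)^{n-1}.
\leqno 2.2
$$
Thus the area of $\{s=u\}$ is a multiple of $\int(|x|^2+\kappa u^2)^{n-1}\sqrt{1+|Du|^2}\,dx\,dy$, whose Euler--Lagrange equation is 1.1. The divergence on $\Z\times\R^\ell$ of a field $\xi$ in the $(r,s,y)$ directions is $V^{-1}$ times the flat divergence of $V\xi$.

The subgroup $U(n-1)$ which fixes $\lambda$ pointwise has $F_\lambda$ as its fixed space in $\E$. So invariant vector fields on $\Z\times\R^\ell$ take values in $F_\lambda\times\R^\ell$. For the same reason, the mean curvature vector of an invariant submanifold of $\Z\times\R^\ell$ is tangent to $\Z\times\R^\ell$. In particular $\Z$ is minimal. Since $F_\lambda$ is a linear subspace contained in $\Z$, the shape operator $A_w$ of $\Z$ in any normal direction $w$ satisfies
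$$
\langle A_wf,f\rangle=0\ \text{ for }f\in F_\lambda,\qquad \tr_{H_p}A_w=0 .
\leqno 2.3
$$
We also need a bound which is independent of $n$. There is an absolute constant $c_1$ such that
$$
\dist(p'-p,\,T_p\Z)\le c_1|p'-p|^2/|p|,\qquad p,p'\in\Z,\ p\ne0 .
\leqno 2.4
$$
Indeed the matrices $Q$ with range in a complex line of $\C^2$ form the cone over a compact submanifold, so they satisfy an inequality of this form. Any two complex lines in $\C^n$ lie in a copy of $\C^2$. Taking trace-free parts and using 2.1 then gives 2.4.

We work with sets rather than graphs. Sets are subsets of $\Z\times\R^\ell$, taken modulo null sets, and perimeter is computed in the manifold $(\Z\setminus\{0\})\times\R^\ell$. We call $\{0\}\times\R^\ell$ the \emph{axis}. The tube $\{\rho<t\}$ has locally volume $O(t^{N+1})$. By a cut-off argument the axis therefore contributes nothing to the divergence theorem for bounded vector fields. In particular, if $E$ has finite perimeter, then $\partial[\![E]\!]$ is an integral current in $\E\times\R^\ell$ whose mass is the perimeter of $E$.

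{\bf 2.5 Definition.} An invariant set $E$ is \emph{minimizing} in a cylinder $\Cy_R(y_0)$ if, in every smaller concentric cylinder $O$, it has finite perimeter and $\Per(E;O)\le\Per(E';O)$ for all invariant $E'$ which agree with $E$ outside a compact subset of $O$. The compact subset may meet the axis.

\begin{state}{2.6 Lemma.}
Let $E$ be minimizing in $\Cy_R(y_0)$.

\emph{(i)} $E$ also minimizes perimeter among sets which are not invariant.

\emph{(ii)} If $n\ge n_0$, where $n_0$ is an absolute constant, then $M=\partial[\![E]\!]$ is area minimizing in the Euclidean domain $\Cy_R(y_0)$.
\end{state}

\begin{proof}{Proof:}
Let $g$ be an integrable function on $\Z\times\R^\ell$ with compact support in $O$. We first claim that
$$
\Per(E;O)\le\sup_\xi\int(\chi_E+g)\dv\xi ,
\leqno(1)
$$
where $\xi$ runs over smooth invariant fields with $|\xi|\le1$ and compact support in $O$ away from the axis. Let $\bar g$ be the average of $g$ over $U(n)$, and let $f=\chi_E+\bar g$. Averaging the test fields shows that the right side of (1) is $\int_O|Df|$. By the coarea formula this is at least $\int_0^1\Per(\{f>t\};O)\,dt$. For $0<t<1$ the set $\{f>t\}$ is an invariant competitor for $E$. This proves (1), and (i) follows.

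For (ii) we construct a retraction. In this proof $C$ denotes absolute constants. Let $w$ be normal to $\Z$ at $p$, and put $t=|w|/|p|$. By 2.4 we have $\|A_w\|\le2c_1t$ and
$$
|p+w-p'|^2\ge|w|^2+(1-2c_1t)|p'-p|^2,\qquad p'\in\Z .
$$
Hence $(p,w)\mapsto p+w$ is a diffeomorphism on $\{t<1/(2c_1)\}$. For a constant $\Lambda\ge\max\{1,16c_1^2\}$ define
$$
\Pi(p+w,y)=(\beta p,y),\qquad \beta=1-\Lambda t^2,\qquad\text{if }t<\Lambda^{-1/2},
$$
and put $\Pi(X,y)=(0,y)$ elsewhere. The map $\Pi$ is Lipschitz, is the identity on $\Z\times\R^\ell$, and does not increase $|X|$. We claim that, for suitable $\Lambda$ and all large $n$,
$$
|\Pi^*(\iota_\xi\mathrm{vol})|\le1\quad\text{for all $\xi$ as in (1)},
\leqno(2)
$$
where vol is the volume form of $\Z\times\R^\ell$.

We need only consider points with $\beta>0$. Since $\xi\in F_\lambda\times\R^\ell$, we can write $\iota_\xi\mathrm{vol}=\omega_H\wedge\omega_F$, where $\omega_H$ is the volume form of $H_p$ and $\omega_F=\iota_\xi(\mathrm{vol}_{F_\lambda}\wedge dy)$. The differential of $p+w\mapsto p$ is $B=(I-A_w)^{-1}$ composed with the projection onto $T_p\Z$. We have $\|B\|\le2$ and $\|B^2-I-2A_w\|\le Ct^2$.

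Because $p\perp H_p$, the derivative of $\beta$ does not enter $\Pi^*\omega_H$. The inequality $\det S\le e^{\tr(S-I)}$, applied to the compression $S$ of $B^2$ to $H_p$, together with 2.3 gives
$$
|\Pi^*\omega_H|\le\beta^{N-2}e^{C(N-2)t^2}\le e^{(C-\Lambda)(N-2)t^2}.
$$
A unit covector $f\in F_\lambda$ pulls back to $\beta Bf+\langle f,p\rangle\,d\beta$. By 2.3 we have $|Bf|^2\le1+Ct^2$. Moreover
$$
|p|\,d\beta=-2\Lambda t\,\bigl(d|w|-t\,d|p|\bigr),
$$
where $d|w|$ is a unit covector normal to $T_p\Z$, and $d|p|$ is tangential with length at most $2$. So the pull-back of $f$ has squared length at most
$$
(|Bf|+4\Lambda t^2)^2+4\Lambda^2t^2\le1+C\Lambda^2t^2 .
$$
The $F_\lambda$ and $\R^\ell$ components of $\xi$ give parts of $\omega_F$ of different degrees in $dy$, and these remain orthogonal after pull-back. Therefore $|\Pi^*\omega_F|^2\le(1+C\Lambda^2t^2)^3$. As $\Pi^*\omega_H$ is simple, the left side of (2) is at most
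$$
\exp\bigl(\bigl[(C-\Lambda)(N-2)+C\Lambda^2\bigr]t^2\bigr).
$$
Choosing first $\Lambda\ge2C$ and then $N-2\ge2C\Lambda$ proves (2).

Now let $M'=M+\partial G$, where $G$ is an integral current with compact support in $O$. Off the axis, $\Pi_\#G$ is integration over $\Z\times\R^\ell$ against an integrable function $g$ with compact support in $O$. Outside $O$ the map $\Pi$ is the identity on $\spt M'$. Hence by (2)
$$
\int(\chi_E+g)\dv\xi=(\Pi_\#M')(\iota_\xi\mathrm{vol})\le\|M'\|(O),
$$
and (1) gives $\|M\|(O)\le\|M'\|(O)$.
\end{proof}

\section{The Foliation}

From now on constants may depend on $n$ and $\ell$. Let
$$
h=\frac{v'}v=\tan\theta\;\frac{n-1-(2n-1)\sin^2\theta}{n-1+\sin^2\theta}.
$$
Then $h>0$ on $(0,\theta_*)$ and $h<0$ on $(\theta_*,\frac\pi2)$, with $h'(0)=1$ and $h'(\theta_*)=-(2-\frac1n)$. We define $\mu$ by
$$
\mu(N-\mu)=2-\tfrac1n,\qquad 0<\mu<\tfrac12 .
$$
We can also write $h=-\tan\theta+q$, where $q=\sin2\theta/(1+\frac{\sin^2\theta}{n-1})$. We have $0\le q\tan\theta\le2$ and $-3\le q'\le2$. Therefore
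$$
h'\le1,\qquad h'+h^2=-1-2q\tan\theta+q'+q^2\ge-8 .
\leqno 3.1
$$

By 2.2, the hypersurface $\log\rho=t(\theta)$ of $\Z$ has area proportional to $\int e^{Nt}v\sqrt{1+t'^2}\,d\theta$. It is minimal exactly when $t''=(1+t'^2)(N-ht')$. In terms of $Y=ht'$ this equation is
$$
hY'=h'Y+(h^2+Y^2)(N-Y).
\leqno 3.2
$$

\begin{state}{3.3 Lemma.}
Equation \emph{3.2} has a Lipschitz solution on $[0,\frac\pi2]$ with
$$
n-\tfrac14<Y<N+2,\qquad Y(\theta_*)=N-\mu .
$$
It is real analytic except possibly at $\theta_*$, and it is even about $\frac\pi2$.
\end{state}

\begin{proof}{Proof:}
We use the theorem of Briot and Bouquet \cite[Chapter 11]{Hil76}: if $F$ is analytic, $F(0,Y_1)=0$, and $F_Y(0,Y_1)$ is not a positive integer, then $zY'=F(z,Y)$ has a unique analytic solution near $0$ with $Y(0)=Y_1$.

With $z=\theta$, equation 3.2 has this form with $F(0,Y)=Y(1+Y(N-Y))$. We take $Y_1=n+\sqrt{n^2+1}$, where $F_Y<0$. With $z=\frac\pi2-\theta$ it has this form with $F(0,Y)=N-2Y$ and $F$ even in $z$. There we take $Y_1=n$, and the solution is even by uniqueness.

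Continue both solutions towards $\theta_*$, which is the direction in which $h\,d\theta>0$. At the level $Y=n-\frac14$, 3.1 gives
$$
hY'\ge Y\bigl(h'+h^2+Y(N-Y)\bigr)\ge Y\bigl(n^2-\tfrac1{16}-8\bigr)>0 .
$$
At the level $Y=N+2$ we have $hY'\le Y-2Y^2<0$. So both solutions stay between these levels, and they exist up to $\theta_*$.

Finally put $z=\theta-\theta_*$ and $D=Y-(N-\mu)$. Near $z=0$, 3.2 becomes
$$
zD'=\frac{Y(Y-\mu)}{\mu(N-\mu)}\,D+O(|z|),
$$
and the coefficient of $D$ is bounded and greater than $3$. For large $C$ it follows that $(|D|-C|z|)_+/|z|^3$ is nondecreasing in $|z|$ on each side of $0$. Hence $D=O(|z|)$, and the equation then shows that $D'$ is bounded.
\end{proof}

The function $-\mu(\theta-\theta_*)Y/h$ is Lipschitz near $\theta_*$ and equals $1$ there. So we can define
$$
\tau(\theta)=(\theta-\theta_*)\exp\int_{\theta_*}^\theta\Bigl(-\frac{\mu Y}h-\frac1{z-\theta_*}\Bigr)dz,\qquad
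T=\rho^\mu\tau(\theta)\quad(\theta>0),
\leqno 3.4
$$
and we set $T=-\infty$ where $\theta\le0$.

We have $\tau'=-\mu Y\tau/h$. Thus $\tau$ is increasing and locally $C^{1,1}$ on $(0,\frac\pi2]$, and $\tau'(\theta_*)=1$. Near $\frac\pi2$ it is positive, analytic and even, so $T$ is smooth there. Near $0$ it is $-\theta^{-\mu Y(0)}$ times a positive analytic function. In particular
$$
|\theta-\theta_*|\le C|\tau|=C|T|\rho^{-\mu},\qquad T\le C\rho^\mu .
\leqno 3.5
$$
On a level set $\{T=b\}$ with $b\ne0$ we have $t'=Y/h$, so it is minimal. We call the level sets of $T$ the \emph{leaves}. The leaf $\{T=0\}$ is $\bC_*$, and leaves with the same sign of $b$ are dilates of each other.

Define $\alpha\in[-\frac\pi2,\frac\pi2)$ by $\tan\alpha=h/Y$. Then 3.2 says that $\alpha'=Y-N$. Put
$$
\nu=\frac{\nabla T}{|\nabla T|}=\cos\alpha\,e_\theta-\sin\alpha\,e_\rho,\qquad \psi=\frac1{|\nabla T|}.
$$
By the description of $\tau$, both $\nu$ and $\psi$ are locally Lipschitz on $\{\theta\ge0,\ \rho>0\}$, with $\psi=0$ on $\{\theta=0\}$. By homogeneity, almost everywhere on this set,
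$$
\dv\nu=0,\qquad |\nabla\nu|\le C\rho^{-1},\qquad \psi+\rho|\nabla\psi|\le C\rho^{1-\mu}.
\leqno 3.6
$$

\section{Barriers}

For a function $\phi=\phi(\rho,y)$ let $\nabla^\top\phi=\nabla\phi-(\nu\cdot\nabla\phi)\nu$. On $\{\theta>0\}$ define
$$
\cL\phi=\psi^{-1}\dv(\psi\nabla^\top\phi).
$$

\begin{state}{4.1 Lemma.}
We have
$$
\cL\phi=\cos^2\!\alpha\;\phi_{\rho\rho}+\bigl(N\sin^2\!\alpha+(2Y-N+1)\cos^2\!\alpha\bigr)\frac{\phi_\rho}\rho+\Delta_y\phi .
$$
\end{state}

\begin{proof}{Proof:}
Let $e=\cos\alpha\,e_\rho+\sin\alpha\,e_\theta$, so that $\nabla^\top\phi=\phi_\rho\cos\alpha\;e+\nabla_y\phi$. The field $e/\psi$ is $\nabla T$ rotated through a right angle in the $(r,s)$ plane. Hence $e/(V\psi)$ is divergence free on $\Z$, and
$$
\cL\phi=(V\psi^2)^{-1}\partial_e\bigl(V\psi^2\cos\alpha\;\phi_\rho\bigr)+\Delta_y\phi .
$$
Euler's identity gives $\mu T\psi=-\rho\sin\alpha$. So along a leaf with $T\ne0$, the function $V\psi^2$ is a constant multiple of $\rho^{N+1}v\sin^2\alpha$. The formula now follows from the relations
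$$
\partial_e\rho=\cos\alpha,\quad \rho\,\partial_e\theta=\sin\alpha,\quad \alpha'=Y-N,\quad h\cos\alpha=Y\sin\alpha .
$$
\end{proof}

Let $\sigma=2-\mu\in(\frac32,2)$. Since $2Y-N>-\frac12$, the lemma gives
$$
\cL\rho^\sigma\ge\rho^{-\mu}.
\leqno 4.2
$$
At $\theta=\theta_*$ the operator is
$$
\cL_*\phi=\phi_{\rho\rho}+k\rho^{-1}\phi_\rho+\Delta_y\phi,\qquad k=N+1-2\mu .
$$
The coefficients in Lemma 4.1 are Lipschitz in $\theta$, so by 3.5
$$
|\cL\phi-\cL_*\phi|\le C|T|\rho^{-\mu}\bigl(|\phi_{\rho\rho}|+\rho^{-1}|\phi_\rho|\bigr).
\leqno 4.3
$$

In the next lemma $W=\{\rho<R_1,\ |y|<R_2\}$ with $R_1\le3$. The function $\phi(\rho,y)$ is continuous on $\overline W$ and is $C^2$ off the axis, and
$$
[\phi]=\sup_W\bigl(|\nabla\phi|+\rho|\nabla^2\phi|\bigr).
$$

\begin{state}{4.4 Lemma (Comparison).}
There are constants $c_*,C_*>0$ with the following property. Let $E\supset\{\theta\le0\}$ be an invariant set. Suppose $E$ minimizes perimeter in $W$ among invariant sets which agree with it outside a compact set $\Gamma\subset W$, and suppose $[\phi]\le c_*$.

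\emph{(i)} If $D=W\cap E\cap\{T>\phi\}$ lies in $\Gamma$, and $\cL\phi<-C_*[\phi]^2\rho^{-\mu}$ on $D$, then $D$ is null.

\emph{(ii)} If $D=(W\setminus E)\cap\{T<\phi\}$ lies in $\Gamma$, and $\cL\phi>C_*[\phi]^2\rho^{-\mu}$ on $D$, then $D$ is null.
\end{state}

\begin{proof}{Proof:}
Put $\zeta=\psi\nabla\phi$. By 3.6 we have $|\zeta|\le\frac12$ if $c_*$ is small. The unit normal of the level sets of $T-\phi$ is
$$
\xi=\frac{\nu-\zeta}{|\nu-\zeta|}=\nu-\psi\nabla^\top\phi+\mathcal R(\nu,\zeta),
$$
where $\mathcal R$ is smooth and vanishes to second order at $\zeta=0$. The field $\xi$ is locally Lipschitz on $\{\theta\ge0,\ \rho>0\}$, and $|\dv\mathcal R|\le C(|\zeta||\nabla\zeta|+|\zeta|^2|\nabla\nu|)$. By 3.6,
$$
|\dv\xi+\psi\cL\phi|\le C_*\psi\,[\phi]^2\rho^{-\mu}.
\leqno 4.5
$$
In particular $\dv\xi$ is integrable. The divergence theorem then shows that the level sets of $T-\phi$ have finite area near the axis.

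In case (i) we have $\dv\xi>0$ on $D$. Let $D_c=D\cap\{T-\phi>c\}$. For almost every $c>0$, the boundary of $D_c$ consists of a part of the reduced boundary of $E$ and a part of $\{T-\phi=c\}$. On the latter the outer normal is $-\xi$. Since $|\xi|=1$,
$$
\int_{D_c}\dv\xi\le\Per(E;W)-\Per(E\setminus D_c;W)\le0 .
$$
So $D_c$ is null, and we let $c\downarrow0$.

In case (ii) we have $D\subset\{\theta>0\}$ and $\dv\xi<0$ on $D$. We argue in the same way, with $D_c=D\cap\{T-\phi<-c\}$ and the competitor $E\cup D_c$.
\end{proof}

{\bf 4.6 Definition.} $E$ is \emph{$(\phi,\delta)$-trapped} in an open set $W$ if
$$
W\cap\{T<\phi-\delta\}\ \subset\ W\cap E\ \subset\ \{T\le\phi+\delta\}.
$$
Such a set contains $W\cap\{\theta\le0\}$.

\section{Existence Results}

Every polynomial $P$ on $\R^\ell$ extends to a polynomial solution of $\cL_*\widehat P=0$, namely
$$
\widehat P(\rho,y)=\sum_{j\ge0}\gamma_j\,\rho^{2j}\Delta^jP(y),\qquad \gamma_0=1,\quad \gamma_j=-\frac{\gamma_{j-1}}{2j(2j-1+k)} .
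$$
In this section and in \S\S7--8, constants may also depend on $P$.

\begin{state}{5.1 Theorem.}
For all sufficiently small $\eps>0$ there is an invariant set $E$ which is minimizing in $\Cy_2$ and is $(\eps\widehat P,10\eps^{3/2})$-trapped there.
\end{state}

\begin{proof}{Proof:}
Let $E_0=\{T<\eps\widehat P\}$. It has finite perimeter in $\Cy_3$, as in the proof of Lemma 4.4. By compactness and lower semicontinuity, there is a set $E$ of least perimeter in $\Cy_3$ among invariant sets which agree with $E_0$ outside $\Gamma=\overline{\Cy}_2$.

On $\{s\le0\}$ the unit field $\nabla s$ has divergence $\partial_s\log V\le0$. By the divergence theorem, adding $\{s\le0\}$ to $E$ does not increase its perimeter. So we may assume $E\supset\{\theta\le0\}$.

We apply Lemma 4.4 twice, with $W=\Cy_3$, where $1\le10-\rho^\sigma\le10$. First take
$$
\phi=\pm A\eps(10-\rho^\sigma),\qquad A=1+\sup_{\Cy_3}|\widehat P| .
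$$
Then $[\phi]\le C\eps$, and $\pm\cL\phi\le-\eps\rho^{-\mu}$ by 4.2. The sets $D$ lie in $\Gamma$, because $E=E_0$ elsewhere. Hence $E$ is $(0,10A\eps)$-trapped in $\Cy_3$.

Next take
$$
\phi=\eps\widehat P\pm\eps^{3/2}(10-\rho^\sigma).
$$
Again $[\phi]\le C\eps$ and $D\subset\Gamma$. By the first step $|T|\le C\eps$ on $D$. So 4.2 and 4.3 give
$$
\pm\cL\phi\le(C\eps^2-\eps^{3/2})\rho^{-\mu}\quad\text{on }D .
$$
For small $\eps$, Lemma 4.4 shows that both sets $D$ are null.
\end{proof}

\section{Compactness and Improvement of Flatness}

We use the regularity theory of De Giorgi and Allard in the following standard form (see \cite{Sim83}).

{\bf 6.1} \emph{If perimeter minimizing sets in a smooth Riemannian manifold converge locally in measure to a set with smooth boundary, then on compact subsets their boundaries are eventually smooth graphs over the limit boundary, and they converge to it smoothly.}

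By Lemma 2.6(i) this applies to minimizing sets away from the axis.

We also need an estimate for the linearized equation. Its solutions are the $\beta$-harmonic functions of \cite{Sim21}, and we include a short proof of the estimate.

\begin{state}{6.2 Lemma.}
Let $\cL_*f=0$ and $|f|\le1$ on $\{0<\rho<1,\ |y|<1\}$. Then there is an affine function $\bar l(y)$, with $|\bar l(0)|+|D\bar l|\le C_1$, such that
$$
|f-\bar l|\le C_1(\rho^2+|y|^2)\qquad\text{for }\rho\le\tfrac12,\ |y|\le\tfrac12 .
$$
Here $C_1=C_1(n,\ell)$.
\end{state}

\begin{proof}{Proof:}
The function $\rho^{1-k}$ is a solution which tends to $+\infty$ as $\rho\to0$. So the maximum principle holds for bounded functions, with no condition at $\rho=0$.

Fix an interior point, and translate in $y$ so that it is $(\rho_1,0)$. Write $y=(y_1,y')$. Take $d$ so small that the box $\{\rho>0,\ |\rho-\rho_1|\le d,\ |y_1|\le d,\ |y'|\le d\}$ lies in the domain. On the half $y_1>0$ of this box, compare the odd part of $f$ in $y_1$ with
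$$
d^{-2}\bigl((\rho-\rho_1)^2+|y'|^2+y_1\bigl(Ld-(L-1)y_1\bigr)\bigr),\qquad L=k+\ell+1 .
$$
This function is a supersolution. It is nonnegative on $y_1=0$, and at least $1$ on the other faces with $\rho>0$. Hence $|D_1f(\rho_1,0)|\le L/d$.

The $y$-derivatives of $f$ are again solutions. Repeating the argument bounds all of them up to order three on $\{\rho\le\frac12,\ |y|\le\frac12\}$. Then $(\rho^kf_\rho)_\rho=-\rho^k\Delta_yf=O(\rho^k)$. The limit of $\rho^kf_\rho$ at $\rho=0$ is zero, since otherwise $f$ would be unbounded. So $|f_\rho|\le C\rho$. We take for $\bar l$ the first order Taylor polynomial of $f(0,\cdot)$ at $0$.
\end{proof}

\begin{state}{6.3 Lemma (Improvement of Flatness).}
There are $\vartheta\in(0,\frac14)$ and $\eps_1>0$, depending only on $n$ and $\ell$, with the following property. Let $E$ be minimizing and $(l,\delta)$-trapped in $\Cy_R(y_0)$, where $l$ is an affine function of $y$ and
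$$
|l(y_0)|\le\eps_1R^\mu,\qquad 0<\delta\le\eps_1R^\mu,\qquad |Dl|^2R^{2-\mu}\le\eps_1\delta .
$$
Then $E$ is $(l',\vartheta^{3/2}\delta)$-trapped in $\Cy_{\vartheta R}(y_0)$, for an affine function $l'$ with
$$
|l'(y_0)-l(y_0)|+R\,|Dl'-Dl|\le C_1\delta .
$$
\end{state}

\begin{proof}{Proof:}
Since $T$ is homogeneous of degree $\mu$, we may assume $R=1$ and $y_0=0$. Put $A_1=4C_1+8$ and $A_2=2\ell A_1+1$. Choose $\vartheta<\frac14$ with $(2A_1+1)\vartheta^2\le\vartheta^{3/2}$.

If no $\eps_1$ works, there are counterexamples $E_j,l_j,\delta_j$ with
$$
|l_j(0)|+\delta_j+|Dl_j|^2/\delta_j\to0 .
$$
Then $E_j\to\{\theta<\theta_*\}$. By 6.1, on compact subsets of $\{0<\rho<1,\ |y|<1\}$ the set $E_j$ is eventually of the form $\{\theta<\theta_*+u_j(\rho,y)\}$, with $u_j\to0$ in $C^2$.

On the same subsets, $\{T=l_j\}$ is the graph $\theta=\theta_*+\tilde u_j$ of a $C^{1,1}$ function, and $\tilde u_j\to0$ in $C^1$. Since $\cL l_j=0$, 4.5 shows that the mean curvature of this graph is $O(|Dl_j|^2)=o(\delta_j)$.

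The functions $(u_j-\tilde u_j)/\delta_j$ are locally bounded. Subtracting the two mean curvature equations shows that they solve linear elliptic equations whose right sides tend to zero locally uniformly. The coefficients converge locally uniformly to those of the linearized equation, which by 2.2 is
$$
\varphi_{\rho\rho}+(N+1)\rho^{-1}\varphi_\rho+\Delta_y\varphi+\mu(N-\mu)\rho^{-2}\varphi=0 .
$$
By the interior $W^{2,p}$ estimates \cite[Theorem 9.11]{GT}, a subsequence converges locally uniformly to a solution $\varphi$.

Let $f_j(\rho,y)$ be the value of $(T-l_j)/\delta_j$ on $\partial E_j$. As $\tau'(\theta_*)=1$, the $f_j$ converge locally uniformly to $f=\rho^\mu\varphi$. This function satisfies $|f|\le1$ and $\cL_*f=0$. Let $\bar l$ be as in Lemma 6.2, and put $l_j'=l_j+\delta_j\bar l$.

It remains to control $E_j$ near the axis. Choose $\rho_0\in(0,\vartheta)$ with $C_1\rho_0^2+A_2\rho_0^\sigma\le\frac12\vartheta^2$. On $W=\{\rho<\rho_0,\ |y|<\frac12\}$ let
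$$
\phi_j=l_j+\delta_j\,g,\qquad g=\bar l+\vartheta^2+A_1|y|^2-A_2\rho^\sigma .
$$
On $\rho=\rho_0$ we have $g\ge f+\frac12\vartheta^2$, and on $|y|=\frac12$ we have $g\ge2$. So for large $j$ the set $W\cap E_j\cap\{T>\phi_j\}$ lies in a compact subset of $W$. By 4.2,
$$
\cL\phi_j\le\delta_j(2\ell A_1-A_2\rho^{-\mu})\le-\delta_j\rho^{-\mu},
$$
while $[\phi_j]^2\le C(|Dl_j|^2+\delta_j^2)=o(\delta_j)$. Lemma 4.4(i) gives $W\cap E_j\subset\{T\le\phi_j\}$. Reversing the signs of the last three terms of $g$ and using Lemma 4.4(ii) gives the corresponding lower bound.

Thus $E_j$ is $(l'_j,(A_1+1)\vartheta^2\delta_j)$-trapped in $\Cy_\vartheta\cap\{\rho<\rho_0\}$. On the rest of $\Cy_\vartheta$, uniform convergence gives $|f_j-\bar l|\le(2C_1+1)\vartheta^2$ for large $j$. So $E_j$ is $(l_j',\vartheta^{3/2}\delta_j)$-trapped in $\Cy_\vartheta$, a contradiction.
\end{proof}

\section{Tangent Cones and Regularity}

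Let $P$, $\eps$ and $E$ be as in Theorem 5.1, and let $M=\partial[\![E]\!]$.

{\bf 7.1 Definition.} A point $y\in B_1$ belongs to $S_+$ if, for some $c>0$, the inclusion $\{T<c\}\subset E$ holds near $(0,y)$. It belongs to $S_-$ if, for some $c>0$, the inclusion $E\subset\{T\le-c\}$ holds near $(0,y)$. The rest of $B_1$ is denoted $S_0$.

The sets $S_\pm$ are open. By Theorem 5.1,
$$
B_1\cap\{\pm P>10\eps^{1/2}\}\subset S_\pm .
\leqno 7.2
$$

\begin{state}{7.3 Theorem.}
If $\eps$ is sufficiently small, then:

\emph{(i)} If $y_0\in S_+$, then $(0,y_0)\notin\spt M$.

\emph{(ii)} If $y_0\in S_-$, then the unique tangent cone of $M$ at $(0,y_0)$ is $\bC_0\times\R^\ell$, with multiplicity one.

\emph{(iii)} If $y_0\in S_0$, then the unique tangent cone of $M$ at $(0,y_0)$ is $\bC_*\times\R^\ell$, with multiplicity one. Moreover there is a vector $a(y_0)$, with $|a(y_0)-\eps DP(y_0)|\le C\eps^{5/4}$, such that
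$$
E\text{ is }\bigl(a(y_0)\cdot(y-y_0),\ C\eps^{9/8}R^{3/2}\bigr)\text{-trapped in }\Cy_R(y_0)\text{ for all }R\le\eps^{1/4}.
$$

\emph{(iv)} Off the axis, $M$ is a connected smooth submanifold of $\Cy_1$.
\end{state}

\begin{proof}{Proof:}
By 3.5, the set $\{T<c\}$ contains a neighborhood of the axis when $c>0$. This gives (i).

In case (ii) we have $\{\theta\le0\}\subset E\subset\{\theta\le0\}\cup\{\tau\le-c\rho^{-\mu}\}$ near $(0,y_0)$. So the blow-ups of $E$ converge to $\{\theta\le0\}$, and those of $M$ converge to the boundary of this set. The masses converge too, because $E$ is minimizing. This gives (ii), and it shows that $S_+\cap S_-=\emptyset$.

For the other two claims fix $y_0\in B_1$, and let $R_j=\vartheta^j\eps^{1/4}$. By Theorem 5.1 and Taylor's formula, $E$ is $(l_0,\delta_0)$-trapped in $\Cy_{R_0}(y_0)$, where
$$
l_0(y)=\eps P(y_0)+\eps DP(y_0)\cdot(y-y_0),\qquad \delta_0=C_0\eps^{3/2},
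$$
and $C_0\ge10$ is independent of $\eps$ and $y_0$. Put $\delta_j=\vartheta^{3j/2}\delta_0=C_0\eps^{9/8}R_j^{3/2}$.

We apply Lemma 6.3 repeatedly to obtain affine functions $l_j$ such that $E$ is $(l_j,\delta_j)$-trapped in $\Cy_{R_j}(y_0)$. As long as this continues,
$$
|Dl_j-\eps DP(y_0)|\le C_1\sum_{i<j}\delta_i/R_i\le C\eps^{5/4}.
\leqno(1)
$$
So $|Dl_j|\le C\eps$. Since $\mu<\frac12$, the second and third hypotheses of Lemma 6.3 then hold at every step, provided $\eps$ is small. The process can stop only at an index $j$ with
$$
|l_j(y_0)|>\eps_1R_j^\mu .
\leqno(2)
$$
Suppose it does, and put $b=l_j(y_0)$. Then $\delta_j+|Dl_j|R_j\le C\eps R_j\le C\eps|b|$. Hence
$$
E\text{ is }(b,C\eps|b|)\text{-trapped in }\Cy_{R_j}(y_0),
\leqno(3)
$$
and so $y_0\in S_+\cup S_-$.

If $y_0\in S_0$, the process therefore never stops, and $l_j(y_0)\to0$. Summing the increments gives $|l_j(y_0)|+R_j|Dl_j-a(y_0)|\le C\delta_j$, where $a(y_0)=\lim Dl_j$. With (1) this proves the estimates in (iii). In particular $E$ is $(0,C\eps R)$-trapped in $\Cy_R(y_0)$. Its blow-up by the factor $1/R$ is then $(0,C\eps R^{1-\mu})$-trapped in $\Cy_1$. So the blow-ups converge to $\{\theta<\theta_*\}$, and (iii) follows.

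For (iv), let $(p,y_0)\in\spt M\cap\Cy_1$ with $\rho_1=|p|>0$. Consider the shell
$$
\Sigma=\{\tfrac12\rho_1<\rho<\tfrac32\rho_1,\ |y-y_0|<\tfrac12\rho_1\}.
$$
After rescaling to $\rho_1=1$, the leaves which meet $\overline\Sigma$, together with $\bC_0$, form a compact family of smooth minimal hypersurfaces. By 6.1 there is therefore $\eta_0=\eta_0(n,\ell)>0$ with the following property. Suppose that, for some $b$, the set $E$ agrees with $\{T<b\}$ at all points of $\Sigma$ whose distance from $\{T=b\}$ exceeds $\eta_0\rho_1$. Then in a slightly smaller shell $M$ is a smooth graph of small gradient over $\{T=b\}$.

We verify this condition in three cases.

If $\rho_1>\frac12R_0$, then $|T|\le C\eps$ on $\spt M$. By 3.5 we have $|\theta-\theta_*|\le C\eps^{1-\mu/4}$ on $\Sigma\cap\spt M$, and we take $b=0$.

If $\frac12R_{j+1}<\rho_1\le\frac12R_j$ and the process continues past $j$, then $|T|\le2\eps_1R_j^\mu$ on $\Sigma\cap\spt M$. So $|\theta-\theta_*|\le C(n,\ell)\,\eps_1$ there. Lemma 6.3 remains true when $\eps_1$ is decreased, so we may assume that $\eps_1$ was chosen small enough for $b=0$ to work.

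If the process stops at $j$ and $\rho_1\le\frac12R_j$, we use (3). The two leaves $\{T=b\pm C\eps|b|\}$ are dilates of $\{T=b\}$ by factors $1+O(\eps)$. So the condition holds with this $b$.

This proves smoothness. Each leaf is connected and extends to $\rho=\infty$, with $\rho$ monotone along its profile. The graphical description therefore joins each point of $M$ with $\rho_1\le\frac12$, within its slice, to a point with $\rho\ge\frac54\rho_1$. The part of $M$ in $\Cy_1\cap\{\rho>\frac14\}$ is a graph over a connected part of $\bC_*\times\R^\ell$. Hence $M$ is connected off the axis.
\end{proof}

\section{$\sing M=\{0\}\times\Phi(K)$}

\begin{proof}{Proof of Theorem 1.4:}
Let $d$ be the signed distance to $\partial K$, negative inside $K$. Choose $t_0>0$ so that the closed set $\{|d|\le t_0\}$ lies in a tubular neighborhood of $\partial K$ inside $B_1$. Let $\tilde d$ be a smooth function which equals $d$ on this set, and which elsewhere has the sign of $d$ and satisfies $|\tilde d|\ge t_0$.

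Given a small $\eta'>0$, choose a polynomial $P$ with $|P-\tilde d|_{C^1(B_1)}\le\eta'$. Let $E$ and $M$ be as in \S7, with $\eps$ small in terms of $P$, $\eta$ and $\eta'$.

By Lemma 2.6(ii), $M$ is area minimizing. By Theorem 7.3 its regular set is connected, and
$$
\sing M=\{0\}\times(S_-\cup S_0).
$$
By 3.5 and Theorem 5.1 we have $\rho|\theta-\theta_*|\le C\eps$ on $\spt M$, which gives 1.4(iii). It remains to find $\Phi$ which maps the interior of $K$ to $S_-$ and $\partial K$ to $S_0$.

Let $y_0,y_1\in S_0$ be distinct, with $R=4|y_1-y_0|\le\eps^{1/4}$. Both of the trappings given by Theorem 7.3(iii) hold in $\Cy_{R/2}(y_0)$. The two affine functions are bounded there by $C\eps R$, while on each slice of this cylinder $T$ takes every value less than $cR^\mu$, for a fixed $c>0$. So the two trappings are compatible only if the affine functions differ by at most $C\eps^{9/8}R^{3/2}$ on $\{|y-y_0|<R/2\}$. Hence
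$$
|a(y_0)\cdot(y_1-y_0)|\le C\eps^{9/8}|y_1-y_0|^{3/2},\qquad
|a(y_1)-a(y_0)|\le C\eps^{9/8}|y_1-y_0|^{1/2}.
\leqno(1)
$$
By 7.2 and Theorem 7.3(iii), we also have
$$
|P|\le10\eps^{1/2},\qquad |d|\le2\eta',\qquad |\eps^{-1}a-Dd|\le2\eta'\qquad\text{on }S_0 .
\leqno(2)
$$
Moreover 7.2 gives $\{d\le-t_0\}\subset S_-$ and $B_1\cap\{d\ge t_0\}\subset S_+$.

Consider a normal segment of $\partial K$ running from $d=-t_0$ to $d=t_0$. Its end points lie in the disjoint open sets $S_-$ and $S_+$, so it meets $S_0$. The polynomial $P$ has slope at least $\frac12$ along it. So by (2), any two points of $S_0$ on the segment are at most $40\eps^{1/2}$ apart. For small $\eps$, (1) and (2) then force them to coincide. Thus the segment meets $S_0$ exactly once. It lies in $S_-$ before that point and in $S_+$ after it.

It follows that $S_0$ is the normal graph of a function $\gamma$ on $\partial K$. This function is continuous because $S_0$ is compact. By (1) the graph is of class $C^{1,1/2}$, with normal direction $a$. By (2) we then have $|\gamma|_{C^1}\le C(K)\eta'$.

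Fix a smooth function $\chi$ with compact support in $(-t_0,t_0)$ and $\chi(0)=1$. Define
$$
\Phi\bigl(z+tDd(z)\bigr)=z+\bigl(t+\chi(t)\gamma(z)\bigr)Dd(z),\qquad z\in\partial K,\ |t|\le t_0,
$$
and let $\Phi$ be the identity elsewhere. If $\eta'$ is small in terms of $K$ and $\eta$, then $\Phi$ is a $C^1$ diffeomorphism with $|\Phi-\mathrm{id}|_{C^1}<\eta$. It maps the interior of $K$ onto $S_-$ and $\partial K$ onto $S_0$. Parts (i) and (ii) of Theorem 1.4 now follow from Theorem 7.3.
\end{proof}

{\bf 8.1 Remark:} The condition $n\ge n_0$ was used only in Lemma 2.6(ii). For every $n\ge3$, the regular part of $M$ is minimal in $\Z\times\R^\ell$, and hence, by the symmetry argument before 2.3, minimal in $\E\times\R^\ell$. So all the conclusions of Theorem 1.4 hold for $n\ge3$ if ``area minimizing'' is replaced by ``minimal''. The case $n=3$, $\ell=1$ gives $7$-dimensional minimal submanifolds of a domain in $\R^{21}$ whose singular set consists of any prescribed number of disjoint closed segments on a line.

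\begin{thebibliography}{BDG69}

\bibitem[BDG69]{BDG69} E.~Bombieri, E.~De Giorgi and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem[DP09]{DP09} G.~De Philippis and E.~Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova \textbf{121} (2009), 233--241.

\bibitem[DY06]{DY06} W.~Ding and Y.~Yuan, \emph{Resolving the singularities of the minimal Hopf cones}, J. Partial Differential Equations \textbf{19} (2006), 218--231.

\bibitem[FS23]{FS23} K.~Fouladgar and L.~Simon, \emph{The Symmetric Minimal Surface Equation}, arXiv, January 2023.

\bibitem[GT]{GT} D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[HS26]{HS26} A.~Halavati and L.~Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.

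\bibitem[HS85]{HS85} R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem[Hil76]{Hil76} E.~Hille, \emph{Ordinary differential equations in the complex domain}, Wiley, 1976.

\bibitem[Law91]{Law91} G.~Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. \textbf{91} (1991), no.~446.

\bibitem[LO77]{LO77} H.~B.~Lawson and R.~Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. \textbf{139} (1977), 1--17.

\bibitem[Liu21]{Liu21} Z.~Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities}, arXiv:2110.13137.

\bibitem[Liu26]{Liu26} Z.~Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

\bibitem[MP26]{MP26} R.~Mazzeo and G.~J.~Parker, \emph{Nonproduct minimal submanifolds with cylindrical tangent cones}, arXiv:2610.20862.

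\bibitem[Sav07]{Sav07} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem[Sim83]{Sim83} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{3} (1983).

\bibitem[Sim21]{Sim21} L.~Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inven. Anal. (2021), Paper No.~5.

\bibitem[Sim23]{Sim23} L.~Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. \textbf{197} (2023), 1205--1234.

\bibitem[Sze21]{Sze21} G.~Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem[XYZ19]{XYZ19} X.~Xu, L.~Yang and Y.~Zhang, \emph{Dirichlet boundary values on Euclidean balls with infinitely many solutions for the minimal surface system}, J. Math. Pures Appl. \textbf{129} (2019), 266--300.

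\end{thebibliography}
\end{document}
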